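\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\one}{\mathbf 1}

\title{On Persistent Influence and the Longest Threshold Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kalai and Lifshitz proved that if a monotone Boolean function has a long threshold
interval, then a small set of variables contains an influential variable for each bias in
the interval. We show that one variable serves for all these biases, and we find the best
constant in the exponent of the lower bound on its influence. In particular, if all Shapley
values are at most $t$, then as $t\to0$ the $\epsilon$-threshold interval has length at most
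\[
\Big(\frac1e+o(1)\Big)\frac{1}{\log(1/t)}\,\log\frac{\log\epsilon}{\log(1-\epsilon)},
\]
and tribes attain this bound. The proof also gives the best constant in the KKL theorem:
every balanced Boolean function has a variable of influence at least $(1-o(1))\frac{\log n}{n}$.
\end{abstract}

\section{Introduction}

\subsection{Boolean functions and threshold intervals}

Write $\Omega_n=\{0,1\}^n$, and let $\mu_p$ be the product measure under which each
coordinate equals $1$ with probability $p$. Throughout, $q=1-p$, logarithms are natural, and
$\mu_p(g)$ is the mean of $g$. For $g\colon\Omega_n\to[0,1]$ put
\[
\partial_kg(x)=g(x^{k\to1})-g(x^{k\to0}),\qquad I^p_k(g)=\mu_p(|\partial_kg|),\qquad
I^p(g)=\sum_kI_k^p(g).
\]
The number $I_k^p(g)$ is the \emph{influence} of $k$. We call $g$ \emph{monotone} if
$\partial_kg\ge0$ for all $k$. In that case $\frac{d}{dp}\mu_p(g)=I^p(g)$, by Russo's lemma
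\cite{Rus}. For a nonconstant monotone Boolean function $f$, let $p_\alpha$ be the bias at
which its mean is $\alpha$. The \emph{$\epsilon$-threshold interval} is
$[p_\epsilon,p_{1-\epsilon}]$.

\subsection{The Shapley and Banzhaf values}

Let the voters switch from $0$ to $1$ in a uniformly random order. The \emph{Shapley value}
$\psi_k(f)$ is the probability that the outcome changes when $k$ switches. Owen's formula
\cite{Owe} reads $\psi_k(f)=\int_0^1I_k^p(f)\,dp$. The \emph{Banzhaf value} is
$b_k(f)=I_k^{1/2}(f)$. If $f$ is invariant under a transitive permutation group, all its
Shapley values equal $1/n$.

\subsection{The KKL theorem, sharp thresholds, and earlier work}

By the KKL theorem \cite{KKL}, a balanced Boolean function has a variable of influence at
least $c\frac{\log n}n$. Its biased versions \cite{BKKKL,Tal,FK} bound the threshold interval
of a transitive monotone function by $O(\log(1/\epsilon)/\log n)$. The best constants we know
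of are $c=\frac12-o(1)$ \cite{FS,Ros}, and Rossignol's bound
$(1+o(1))\log\frac{1-\epsilon}{\epsilon}/\log n$ on the length \cite{Ros}. The tribes function
of Ben-Or and Linial \cite{BL} has $c=1+o(1)$. Falik and Samorodnitsky \cite{FS} conjectured
an inequality that would raise $c$ to $1/(2\log2)$, and Rossignol asked for the optimal
length when the threshold is at $1/2$. Larger symmetry groups force shorter intervals; see
\cite{BK} and, for graph properties, the recent preprint \cite{OAI}. We assume no symmetry.

Kalai \cite{Kal} characterized sharp thresholds by vanishing Shapley values, and Kalai and
Lifshitz \cite{KL} found the right order of magnitude. Their main theorem, in the form proved
in \cite[Section 3]{KL}, is as follows. If the $\epsilon$-threshold interval has length $h$,
then there is a set $T$ of at most $\epsilon^{-C/h}$ variables such that for each $p$ in the
interval some $k\in T$ has $I_k^p(f)\ge\epsilon^{C/h}$. They deduced that
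$\max_k\psi_k\le t$ implies $h\le C\log(1/\epsilon)/\log(1/t)$. For balanced $f$ they also
deduced that $\max_kb_k\le t$ implies $\max_k\psi_k\le C\log\log(1/t)/\log(1/t)$.

\subsection{Main results}

In the following statements $f$ is a nonconstant monotone Boolean function. First, $T$ may be
taken to be a single variable, and the exponent improves near $p=0$ and $p=1$.

\begin{thm}\label{t:one}
Let $0<\epsilon\le\alpha<\beta\le1-\epsilon$ and $h=p_\beta-p_\alpha$. Let $\kappa<1$ be the
maximum of $pq\log\frac1{pq}$ over $p\in[p_\alpha,p_\beta]$. Then there is a variable $k$ such
that
\[
I_k^p(f)\ge\epsilon^{C\kappa/h}\qquad\text{for all }p\in[p_\alpha,p_\beta],
\]
where $C$ is an absolute constant.
\end{thm}

Our main result identifies the exponent. Define
\[
W_{\alpha,\beta}(p)=\max\left\{p\log\frac1p\cdot\log\frac{\log(1-\beta)}{\log(1-\alpha)},\ \
q\log\frac1q\cdot\log\frac{\log\alpha}{\log\beta}\right\}.
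\]

\begin{thm}\label{t:main}
For all $0<\alpha<\beta<1$ and $\delta>0$ there is $t_0>0$ such that the following holds for
$t\le t_0$. Suppose that each variable has influence at most $t$ at some bias in
$[p_\alpha,p_\beta]$, which may depend on the variable. Then
\[
p_\beta-p_\alpha\le\frac{W_{\alpha,\beta}(p_\alpha)+\delta}{\log(1/t)}.
\]
The same bound holds if instead $\psi_k(f)\le t$ for all $k$. Under either hypothesis,
$W_{\alpha,\beta}(p)$ is best possible for all $\alpha,\beta,p$.
\end{thm}

Thus, as $h\to0$, one variable has influence at least
$\exp(-(W_{\alpha,\beta}(p_\alpha)+o(1))/h)$ on the whole interval. Since
$\max_pp\log\frac1p=\frac1e$, we obtain the following.

\begin{cor}\label{c:shap}
Fix $0<\epsilon<1/2$. If $\psi_k(f)\le t$ for all $k$, then as $t\to0$,
\[
p_{1-\epsilon}-p_\epsilon\le\Big(\frac1e+o(1)\Big)\frac1{\log(1/t)}\,
\log\frac{\log\epsilon}{\log(1-\epsilon)}.
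\]
If the threshold tends to $1/2$, then $\frac1e$ may be replaced by $\frac{\log2}2$. Both
constants are optimal.
\end{cor}

With $t=1/n$ this gives the optimal asymptotic constant in the Friedgut--Kalai theorem
\cite{FK} and answers Rossignol's question. The infinitesimal version is a sharp KKL theorem.
Define
\[
J_p(u)=\min\left\{\frac{(1-u)\log(1-u)}{p\log p},\ \frac{u\log u}{q\log q}\right\}.
\]

\begin{thm}\label{t:kkl}
Fix $p\in(0,1)$. If $I_k^p(f)\le t$ for all $k$, then as $t\to0$,
\[
I^p(f)\ge\big(J_p(\mu_p(f))-o(1)\big)\log(1/t),
\]
and the function $J_p$ is best possible. For $p=1/2$ monotonicity is not needed. In
particular, every Boolean function with $\mu_{1/2}(f)=1/2$ has a variable of influence at
least $(1-o(1))\frac{\log n}n$.
\end{thm}

Finally, we remove the $\log\log$ factor from the comparison of the two values. The second
example in \cite{KL} shows that the resulting order $1/\log(1/t)$ is optimal.

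\begin{thm}\label{t:banz}
Let $0<\epsilon<1/2$ and $0<t<1$. If $\epsilon\le\mu_{1/2}(f)\le1-\epsilon$ and $b_k(f)\le t$
for all $k$, then $\max_k\psi_k(f)\le C\log(1/\epsilon)/\log(1/t)$, with $C$ absolute.
\end{thm}

Theorems \ref{t:one} and \ref{t:banz} hold for all values of the parameters. Theorems
\ref{t:main} and \ref{t:kkl} are asymptotic, and we give no rate for their error terms. We do
not prove the non-asymptotic inequality conjectured in \cite{FS}.

\subsection{Two examples}\label{s:ex}

For $\sigma>0$ put
\begin{equation}\label{e:Psi}
A=e^{\sigma/(p\log(1/p))},\qquad B=e^{\sigma/(q\log(1/q))},\qquad
\Psi_{p,\sigma}(u)=\min\{1-(1-u)^A,\ u^{1/B}\}.
\end{equation}
Note that $\Psi_{p,\sigma}(\alpha)\le\beta$ if and only if $\sigma\le W_{\alpha,\beta}(p)$,
and that the right derivative of $\Psi_{p,\sigma}(u)$ at $\sigma=0$ is $J_p(u)$.

\subsubsection*{Tribes}
Fix $p$ and $\alpha$. Take $m=\lceil p^{-w}\log\frac1{1-\alpha}\rceil$ disjoint sets of $w$
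variables, and let $f=1$ when some set consists of ones. Then $\mu_r(f)=1-(1-r^w)^m$ and
$n=mw$. As $w\to\infty$ we have $\log n\sim w\log\frac1p$, so
\[
\mu_{p+\sigma/\log n}(f)\to1-(1-\alpha)^A,\qquad
I^p(f)\sim\frac{(1-\alpha)\log(1-\alpha)}{p\log p}\log n .
\]
The Shapley values are $1/n$, and the influences on $[p_\alpha,p_\beta]$ are $n^{-1+o(1)}$.
This attains the first terms in $W$ and $J$.

\subsubsection*{Dual tribes}
Take $m=\lceil q^{-w}\log\frac1\alpha\rceil$, and let $f=1$ when every set contains a one.
Now $\mu_{p+\sigma/\log n}(f)\to\alpha^{1/B}$, and the second terms are attained in the same
way. The two examples prove all the optimality claims in Theorems \ref{t:main} and
\ref{t:kkl} and Corollary \ref{c:shap}.

\subsection{The method}

We restrict the function at random until, for most $j$, the law of the input given that $j$
is pivotal is nearly a product measure. This forces the variables that matter into disjoint
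blocks, each acting through a rare event, as in tribes. An exact inequality for one block then
tensorizes. A separate resampling argument produces the single influential variable.

Random restrictions were used to prove KKL-type theorems in \cite{KKKMS,EKLM}, and
continuous-time processes in \cite{EG}. Letting a moment exponent vary with time follows Gross
\cite{Gro}. The decorrelation step in the proof of Theorem \ref{t:one} follows \cite{KL}.

\section{Preliminaries}

\subsection{Noise operators and a KKL-type bound}

We write $\hat g(S)$ for the coefficients of $g$ in the orthonormal basis
$\prod_{i\in S}(x_i-p)/\sqrt{pq}$ of $L^2(\mu_p)$. We write $g^{\le D}$ and $g^{>D}$ for the
parts of degree at most $D$ and above $D$. Unmarked norms are $L^2(\mu_p)$ or Euclidean norms.
Recall that $\sum_S|S|\hat g(S)^2=pq\sum_j\|\partial_jg\|^2$.

The \emph{monotone coupling} $(x,x')$ of $\mu_p$ and $\mu_{p'}$, for $p<p'$, is given by
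$x_i=\one[Y_i\le p]$ and $x_i'=\one[Y_i\le p']$, with $Y_i$ independent and uniform on
$[0,1]$. Expanding $g$ at bias $p$ and $f$ at bias $p'$ gives \cite{Lif}
\begin{equation}\label{e:onesided}
\E[g(x)f(x')]=\sum_S\rho^{|S|}\hat g(S)\hat f(S),\qquad\rho^2=\frac{p(1-p')}{p'(1-p)}.
\end{equation}

\begin{lem}\label{l:low}
For $g\colon\Omega_n\to[0,1]$ and $D>0$,
\[
\sum_{0<|S|\le D}\hat g(S)^2\le\sum_j\min\big\{I_j^p(g),\ (3/\sqrt{pq})^D\,I_j^p(g)^{3/2}\big\}.
\]
\end{lem}

\begin{proof}
This is the argument of \cite{KKL}. The left side is at most
$\sum_j\|(\partial_jg)^{\le D}\|^2$. A function $u$ of degree at most $D$ satisfies
$\|u\|_4\le3^{D/2}(pq)^{-D/4}\|u\|_2$ \cite[Chapter 10]{OD}. By H\"older's inequality,
$\|(\partial_jg)^{\le D}\|^2\le(3/\sqrt{pq})^D\|\partial_jg\|_{4/3}^2$. Now use
$|\partial_jg|\le1$.
\end{proof}

The operator $T_\rho$ resamples each coordinate from $\mu_p$ with probability $1-\rho$. It
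satisfies $\partial_jT_\rho=\rho T_\rho\partial_j$ and the standard pointwise bound
\begin{equation}\label{e:grad}
\sum_j(\partial_jT_\rho u)^2\le\frac{T_\rho(u^2)}{pq(1-\rho)}.
\end{equation}
Indeed, given $x$, the coordinates of its noisy copy are independent with variances at least
$pq(1-\rho)$, and \eqref{e:grad} is Bessel's inequality for the linear part of $u$ under this
product measure.

\subsection{Increasing sets and the function $\Psi$}

For an increasing set $\mathcal A\ne\emptyset$, the ratio $\log\mu_p(\mathcal A)/\log p$ is
nonincreasing in $p$ \cite[Theorem 2.38]{Gri}. Applying this also to the dual set, we get for
$p<p'<1$
\begin{equation}\label{e:growth}
\mu_{p'}(\mathcal A)\ge\mu_p(\mathcal A)^{\log p'/\log p},\qquad
1-\mu_{p'}(\mathcal A)\le(1-\mu_p(\mathcal A))^{\log(1-p')/\log q}.
\end{equation}
The function $\Psi=\Psi_{p,\sigma}$ is concave, fixes $0$ and $1$, and has all its slopes in
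$[1/B,A]$.

\begin{lem}\label{l:Psi}
At each $u\in(0,1)$ there is a supergradient $\Psi'(u)$ such that for all $v\in[0,1]$,
\[
\Psi'(u)(v-u)\le A\,(\Psi(v)-\Psi(u))_+-B^{-1}(\Psi(u)-\Psi(v))_+ .
\]
\end{lem}

\begin{proof}
Let $w=\Psi(u)\ge u$. By \eqref{e:Psi}, $A\ge\frac{\log(1-w)}{\log(1-u)}$ and
$B\ge\frac{\log u}{\log w}$. The function $\frac{(1-u)\log(1-u)}{u\log u}$ is increasing,
because $\frac1u\log\frac1{1-u}$ increases and $\frac1{1-u}\log\frac1u$ decreases. Hence
$AB\ge\frac{w(1-u)}{u(1-w)}$, that is, $\frac w{Bu}\le A\frac{1-w}{1-u}$. The derivative of a
branch of $\Psi$ that is active at $u$ is one of these two numbers; call it $\Psi'(u)$. By
concavity, the chord from $u$ to $v$ has slope at least $\frac{1-w}{1-u}\ge\Psi'(u)/A$ if
$v>u$, and at most $\frac wu\le B\Psi'(u)$ if $v<u$.
\end{proof}

\subsection{Pivotal measures}\label{s:piv}

Let $p\in[p_0,1-p_0]$ and $\mu=\mu_p$. From here through Section \ref{s:two}, the constants
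$C,c$ depend only on $p_0$. For a monotone $g\colon\Omega_n\to[0,1]$ put
\[
d_j=I_j^p(g),\qquad\ell_j=\log(1/d_j),\qquad Q_j=(\partial_jg/d_j)\,\mu .
\]
Variables with $d_j=0$ are ignored. Define $y_j=(y_{jk})_k$ by $\E_{Q_j}x_k=p+y_{jk}$. Then
\begin{equation}\label{e:sym}
d_jy_{jk}=pq\,\mu(\partial_j\partial_kg)=d_ky_{kj}.
\end{equation}
Let $\phi(y)=\KL(\mathrm{Ber}(p+y)\|\mathrm{Ber}(p))$, so that $2y^2\le\phi(y)\le y^2/(pq)$,
and set
\[
\Delta_j=\ell_j-\sum_k\phi(y_{jk}).
\]
Let $\Pi_j$ be the product of the marginals of $Q_j$. Since $\partial_jg\le1$,
\[
0\le\KL(Q_j\|\Pi_j)=\KL(Q_j\|\mu)-\sum_k\phi(y_{jk})\le\Delta_j.
\]

We need two facts. First, suppose that $x_k$ is fixed to a random $\mathrm{Ber}(p)$ value. For
$j\ne k$ this multiplies $d_j$ by a random factor $Z\le1/p_0$, with $\E Z=1$ and
$\E Z\log Z=\phi(y_{jk})$. For $0<\gamma\le1$ the function
$\gamma(1+\gamma)p_0^{-\gamma}z\log z-z^{1+\gamma}$ is convex on $[0,1/p_0]$, so
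\begin{equation}\label{e:moment}
\E Z^{1+\gamma}\le1+\gamma(1+C_0\gamma)\phi(y_{jk}),\qquad C_0=C_0(p_0).
\end{equation}
Second, if $Q$ has the same marginals as a product measure $\Pi$ on $\Omega_n$, then
\begin{equation}\label{e:conc}
\E_Q|\langle v,x-\E_Qx\rangle|\le C\|v\|\sqrt{\KL(Q\|\Pi)+1}\qquad(v\in\mathbb R^n).
\end{equation}
Indeed, by the variational formula for entropy and Hoeffding's lemma, $\theta$ times the left
side is at most $\KL(Q\|\Pi)+\log2+\theta^2\|v\|^2/8$ for every $\theta>0$.

\section{Proof of results}

The main work is the following inequality for two functions at two biases.

\begin{thm}\label{t:two}
For $p_0,\delta\in(0,1/2)$ and $M\ge1$ there are $L_0$ and $\Gamma$ such that the following
holds. Let $p\in[p_0,1-p_0]$, $L\ge L_0$, $0<\sigma\le M$ and $p'=p+(1+\delta)\sigma/L$. Let
$g\colon\Omega_n\to[0,1]$ be monotone, with $\max_jI_j^p(g)\le e^{-L}$ and $I^p(g)\le ML$.
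Then every $f\colon\Omega_n\to[0,1]$ satisfies
\[
\mu_{p'}(f)\ge\Psi_{p,\sigma}(\mu_p(g))-\delta\sigma-\Gamma\,\E[g(x)(1-f(x'))],
\]
where $(x,x')$ is the monotone coupling of $\mu_p$ and $\mu_{p'}$.
\end{thm}

We choose $M_1$ large, then $\eta\le\delta/10$ small, then $K$ large, and put $L_0=K^2$.
Through Section \ref{s:two}, $o(\cdot)$ refers to $K\to\infty$ with $p_0,\delta,M,M_1,\eta$
fixed, and is uniform in everything else.

Put $\omega=(\log K)^{-1/3}$. Given $\lambda\in[K,K^2]$ and a monotone function, define, in
the notation of Section \ref{s:piv},
\[
G=\{j:\ (1-\omega)\lambda\le\ell_j\le\lambda,\ \Delta_j\le\omega\lambda\}.
\]
We call the function \emph{regular} if
\[
\sum_jd_j\le M_1\lambda,\qquad\sum_{j\notin G}d_j\le\omega\lambda,\qquad
\sum_{j:\,\ell_j<(1-\omega)\lambda}d_j\le\omega .
\]

\subsection{Passing to a regular restriction}

\begin{lem}\label{l:freeze}
In the setting of Theorem \ref{t:two} there are numbers $\lambda\in[K,K^2]$ and
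$h\in[\frac{\sigma}{(1-4\eta)\lambda},\frac{2\sigma}\lambda]$, and random restrictions
$g_*,f_*$ of $g,f$ to a common set of variables, with the following properties.
\begin{enumerate}
\item[(a)] The expectations of $g_*(x)$, $f_*(x')$ and $g_*(x)(1-f_*(x'))$ under the monotone
coupling of $\mu_p$ and $\mu_{p+h}$, averaged over the restriction, equal those for $g,f$
under the monotone coupling of $\mu_p$ and $\mu_{p'}$.
\item[(b)] The variance of $\mu_p(g_*)$ is $o(1)$.
\item[(c)] $g_*$ is regular with probability at least $1-3M/M_1-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_1=C_0+2$. For $s\ge0$ put
\[
\tau=\tau_s=(\sqrt L+C_1)e^{-s/2}-C_1,\qquad\lambda=\tau^2,\qquad h_s=(1+\delta)\sigma e^s/L .
\]
We consider only times with $\lambda\ge K$. At these times
$\lambda\le Le^{-s}\le(1+o(1))\lambda$, so $h_s$ lies in the stated range.

We freeze the pairs $(x_k,x'_k)$ in continuous time. Let $g_s,f_s$ be the current
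restrictions, and let $d_j,\ell_j,\Delta_j,y_j$ refer to $g_s$. Call $k$ \emph{weak} if
$\ell_k>\lambda$. Every free variable is frozen at rate $1$ to $(1,1)$ or $(0,0)$, with
probabilities $p$ and $q$. In addition, every weak variable is frozen at rate $1$ to $(1,1)$,
$(0,1)$ or $(0,0)$, with probabilities $p$, $h_s$ and $q-h_s$. In both cases the frozen value
of $x_k$ is $\mathrm{Ber}(p)$.

Let $F(x,x')$ be any function, and consider its mean when the free variables follow the
monotone coupling of $\mu_p$ and $\mu_{p+h_s}$. The growth of $h_s$ changes this mean at rate
$h_s\sum_k\E[F_{k\to(0,1)}-F_{k\to(0,0)}]$. Freezing of the first kind contributes exactly the
negative of this in expectation, and freezing of the second kind contributes zero. Hence (a)
holds at every time.

For a small constant $c_1>0$ define
\[
m_j=e^{(\lambda-\ell_j)/\tau}=e^\tau d_j^{1/\tau},\qquad S=\frac{c_1}\tau\sum_jd_jm_j,\qquad
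I=\sum_jd_j,\qquad I_{\rm w}=\sum_{j\text{ weak}}d_j .
\]
Freezing $k$ changes $I$ by $-d_k$ in expectation, so $I$ has drift $-I-I_{\rm w}$. By
\eqref{e:moment}, freezing $k$ increases $S$ in expectation by at most
\begin{equation}\label{e:gain}
\frac{c_1}\lambda\Big(1+\frac{C_0}\tau\Big)\sum_jd_jm_j\phi(y_{jk}).
\end{equation}
Since $\tau'=-(\tau+C_1)/2$, the explicit dependence on time and freezing of the first kind
together give $S$ a drift of at most
\[
\frac{c_1}\tau\sum_jd_jm_j\left[(\tau+C_0)\frac{\ell_j}\lambda
-\frac{\tau+C_1}2\Big(1+\frac{\ell_j}\lambda\Big)+1-\frac{\Delta_j}\tau\right].
\]
Without its last term, the bracket is an affine function of $\ell_j/\lambda$. It has value
$-1$ at $1$ and slope in $[0,\tau]$. Also $m_j\tau(\ell_j/\lambda-1)\le1$, because $ze^{-z}\le1$.
So this drift is at most
\[
-S-\frac{c_1}\lambda\sum_jd_jm_j\Delta_j+\frac14I_{\rm w}.
\]

For freezing of the second kind we sum \eqref{e:gain} over weak $k$. A weak $j$ has
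$m_j\ell_j\le\lambda+\tau\le2\lambda$, so
\begin{equation}\label{e:weak}
d_jm_j\sum_k\phi(y_{jk})\le2\lambda d_j\qquad(j\text{ weak}).
\end{equation}
If $k$ is weak and $j$ is not, then $d_j\ge d_k$, and \eqref{e:sym} gives
\[
d_jm_j\phi(y_{jk})\le Cd_jm_j(d_k/d_j)^2\phi(y_{kj})\le Cd_km_k\phi(y_{kj}).
\]
We sum this over $j$ and apply \eqref{e:weak} to $k$. The total contribution of the second
kind is then at most $Cc_1I_{\rm w}\le\frac14I_{\rm w}$, for small $c_1$. Altogether,
\[
\frac d{ds}\E[I+S]\le-\E[I+S]-c_1\E X,\qquad\text{where }
X=I_{\rm w}+\frac1\lambda\sum_{j:\,\ell_j\le\lambda}d_j\Delta_j .
\]

Initially $I+S\le2ML$. Therefore $\E[I+S]\le3M\lambda$ at all times, and
$\int e^s\,\E X\,ds\le CML$. It takes time at least $\frac12\log K$ for $\lambda$ to fall from
$K^2$ to $K$. So at some such time $\E X\le CM\lambda/\log K$, and we stop there. The bound on
$\E S$ gives $\E\sum_jd_jm_j\le CM\tau^3$. Consequently
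\[
\E\sum_{\ell_j<(1-\omega)\lambda}d_j\le CM\tau^3e^{-\omega\tau}=o(\omega),\qquad
\E\sum_{j\notin G}d_j\le o(\omega)+\frac{CM\lambda}{\omega\log K}=o(\omega\lambda).
\]
Markov's inequality now gives (c).

Finally, $\mu_p(g_s)$ is a martingale. Its variance grows at rate at most
$\E\sum_jd_j^2\le e^{-\tau}\E\sum_jd_jm_j\le CM\tau^3e^{-\tau}$. The integral of this over
time is at most $CM\int_{\sqrt K}^\infty\tau^2e^{-\tau}d\tau=o(1)$, which proves (b).
\end{proof}

\subsection{Regular functions have blocks}

Put $\rho=1-\eta/\lambda$ and $\bar\pi=e^{-(1-3\eta)\lambda}$.

\begin{lem}\label{l:blocks}
Let $g$ be regular and $u_k=T_\rho\partial_kg$. There are disjoint sets $V\subseteq G$, called
blocks, and functions $\chi_V\colon\{0,1\}^V\to[0,1]$, such that $\mu(\chi_V)\le\bar\pi$,
$\sum_{k\in V}\|\partial_k\chi_V\|_\infty^2=o(1)$, and
\begin{equation}\label{e:blocks}
\sum_V\sum_{k\in V}\|(1-\chi_V)u_k\|^2+\sum_{k\text{ in no block}}\|u_k\|^2
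\le(\eta M_1+o(1))\lambda .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: linear tests.}
We have $0\le u_j\le1$, and $\tilde Q_j=(u_j/d_j)\mu$ is the law of a noisy copy of
$x\sim Q_j$. Write $\mathbf p=(p,\dots,p)$. For $j\in G$ we have
$\sum_i\phi(y_{ji})\in[(1-2\omega)\lambda,\lambda]$, and so $\|y_j\|^2\le\lambda/2$. The mean
of $\tilde Q_j$ is $\mathbf p+\rho y_j$, which is within distance $1$ of $\mathbf p+y_j$. Noise
does not increase relative entropy, so \eqref{e:conc} gives
\begin{equation}\label{e:lin}
\E_{\tilde Q_j}|\langle v,x-\mathbf p-y_j\rangle|=o(\sqrt\lambda)\,\|v\|\qquad(j\in G).
\end{equation}

For $k\in G$ and a set $V$, let $\Lambda_{k,V}(x)$ be the logarithm of the density, with
respect to $\mu$, of the product measure on $\{0,1\}^V$ with biases $p+(1-\eta^3)y_{ki}$. We
regard it as an affine function on $\mathbb R^n$. Its $i$th coefficient is at most
$C\log(1/\eta)|y_{ki}|$ in absolute value, and $\mu(e^{\Lambda_{k,V}})=1$. By \eqref{e:lin},
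for $j\in G$,
\begin{equation}\label{e:test}
\E_{\tilde Q_j}|\Lambda_{k,V}(x)-\Lambda_{k,V}(\mathbf p+y_j)|=o(\lambda).
\end{equation}
Concavity of the logarithm and Pinsker's inequality give, respectively,
\begin{equation}\label{e:means}
\Lambda_{k,V}(\mathbf p+y_k)\ge(1-\eta^3)\sum_{i\in V}\phi(y_{ki}),\qquad
\Lambda_{k,[n]}(\mathbf p+y_j)\le\lambda-2\|y_j-(1-\eta^3)y_k\|^2 .
\end{equation}

Let $R=2\eta^{3/2}\sqrt\lambda$ and $N(j)=\{k\in G:\|y_k-y_j\|\le R\}$. For $j,k\in G$ with
$k\notin N(j)$, the last bound in \eqref{e:means} is at most $(1-4\eta^3)\lambda$. Define
$E_k=\{\Lambda_{k,[n]}\ge(1-2\eta^3)\lambda\}$ for $k\in G$, and $E_k=\emptyset$ otherwise.
By \eqref{e:test} and \eqref{e:means},
\begin{equation}\label{e:wit}
\tilde Q_k(E_k^c)=o(1)\quad(k\in G),\qquad
\tilde Q_j(E_k)=o(1)\quad(j\in G,\ k\notin N(j)).
\end{equation}

\emph{Step 2: $y_j$ is essentially supported on $N(j)$.}
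Call $j\in G$ \emph{stable} if $\|u_j\|^2\ge\eta d_j$. For such $j$, the probability measure
$u_j^2\mu/\|u_j\|^2$ is at most $\tilde Q_j/\eta$. Write its mean as $\mathbf p+z_j$. Then
\eqref{e:lin} gives $\|z_j-y_j\|=o(\sqrt\lambda)$. Since $\partial_ku_j=\partial_ju_k$,
\begin{align*}
\|u_j\|^2|z_{jk}|&=pq\,|\mu(\partial_k(u_j^2))|\le\mu(u_j|\partial_ju_k|)\\
&\le\sqrt{d_j}\,\|\one_{E_k^c}\,\partial_ju_k\|+\sqrt{d_j\tilde Q_j(E_k)}\,\|\partial_ju_k\| .
\end{align*}
So for stable $j$ and $k\notin N(j)$,
\[
\eta^2d_jz_{jk}^2\le2\|\one_{E_k^c}\,\partial_ju_k\|^2+o(1)\|\partial_ju_k\|^2 .
\]
By \eqref{e:grad}, $\sum_j(\partial_ju_k)^2\le C\lambda u_k/\eta$ pointwise. Summing first
over $j$ and then over $k$, and using \eqref{e:wit} and regularity, we get
\[
\sum_{j\text{ stable}}d_j\sum_{k\notin N(j)}z_{jk}^2
\le\frac{C\lambda}{\eta^3}\sum_kd_k\big(\tilde Q_k(E_k^c)+o(1)\big)=o(\lambda^2).
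\]
The same bound follows with $y_{jk}$ in place of $z_{jk}$. Call $j\in G$ \emph{closed} if
$\sum_{k\notin N(j)}\phi(y_{jk})\le\eta^3\lambda$. We conclude that the stable variables that
are not closed have total influence $o(\lambda)$.

\emph{Step 3: the blocks.}
Let $j,j'$ be closed, with $\|y_j-y_{j'}\|>2R$. Then $N(j)\cap N(j')=\emptyset$. Looking only
at the coordinates in $N(j)$, we find
\[
\|y_j-y_{j'}\|\ge\sqrt{pq\lambda/2}-\sqrt{\eta^3\lambda}>4R,
\]
since $\eta$ is small. Choose a maximal family of closed variables $j$ whose vectors $y_j$
have pairwise distances greater than $2R$. To each of them attach the block
$V=\{k\in G:\|y_k-y_j\|\le2R\}\supseteq N(j)$. These blocks are disjoint and cover all closed
variables. For $k\in V$, \eqref{e:means} and the bound on the coefficients give
\[
\Lambda_{j,V}(\mathbf p+y_k)\ge(1-3\eta^3)\lambda-C\log(1/\eta)\sqrt\lambda\,R\ge(1-\eta)\lambda .
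\]
Let $\chi_V$ be $0$ where $\Lambda_{j,V}\le(1-3\eta)\lambda$, be $1$ where
$\Lambda_{j,V}\ge(1-2\eta)\lambda$, and be linear in $\Lambda_{j,V}$ in between. Markov's
inequality gives $\mu(\chi_V)\le\bar\pi$. Also
$\sum_k\|\partial_k\chi_V\|_\infty^2\le C\log^2(1/\eta)/(\eta^2\lambda)=o(1)$.

For $k\in V$, \eqref{e:test} gives $\|(1-\chi_V)u_k\|^2\le d_k\tilde Q_k(\chi_V<1)=o(d_k)$. A
variable in no block either has $\|u_k\|^2<\eta d_k$, or lies outside $G$, or is stable and
not closed. The last two classes have total influence $o(\lambda)$, and $\|u_k\|^2\le d_k$.
This proves \eqref{e:blocks}.
\end{proof}

\subsection{Planting the rare events}

For a block $V$, put $\pi_V=\mu(\chi_V)$ and $\nu_V=(1-\chi_V)\mu_V/(1-\pi_V)$. Here $\mu_V$
is $\mu_p$ on $\{0,1\}^V$. Applied to a function, $\mu_V$ and $\nu_V$ average over the
variables in $V$ only. Define
\[
U_Vu=(1-\pi_V)u+\mu_V(\chi_Vu).
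\]
Thus a sample of $\mu_V$ is obtained by drawing a background from $\nu_V$ and, with
probability $\pi_V$, replacing it by a sample from $\chi_V\mu_V/\pi_V$. The function $U_Vu$ is
the conditional mean of $u$ given the background. Let $\nu$ be the product of the $\nu_V$ and
of $\mu$ on the remaining variables. Put $H=(\prod_VU_V)g$, so that $\nu(H)=\mu(g)$.

\begin{lem}\label{l:var}
For regular $g$ and the blocks of Lemma \ref{l:blocks}, $\Var_\nu(H)\le C\sqrt{\eta M_1}+o(1)$.
\end{lem}

\begin{proof}
The adjoint of $U_V\colon L^2(\mu_V)\to L^2(\nu_V)$ is $u\mapsto(1-\chi_V)u+\chi_V\nu_V(u)$.
Therefore
\[
P_Vu:=U_V^*U_Vu=(1-\pi_V)(1-\chi_V)(u-\nu_V(u))+\mu_V(u).
\]
This is a Markov operator that preserves $\mu$ and commutes with $\partial_k$ for $k\notin V$.
Put $P=\prod_VP_V$, $\bar g=g-\mu(g)$ and $w=T_\rho g$. For any $D>0$,
\begin{equation}\label{e:three}
\Var_\nu(H)=\langle\bar g,P\bar g\rangle\le\|g-w\|+\|\bar g^{\le D}\|+\|(Pw)^{>D}\| .
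\end{equation}
Take $D=c\lambda$ with $(3/\sqrt{pq})^D\le e^{\lambda/8}$. The first term satisfies
$\|g-w\|^2\le(1-\rho)\sum_S|S|\hat g(S)^2\le\eta M_1$. By Lemma \ref{l:low} and regularity,
$\|\bar g^{\le D}\|^2\le\omega+e^{-\lambda/8}M_1\lambda=o(1)$.

For the third term, note that $\partial_kw=\rho u_k$. If $k$ is in no block, then
$\|\partial_kPw\|\le\|u_k\|$. If $k\in V$, the product rule gives
\[
\|\partial_kPw\|\le\|\partial_kP_Vw\|\le\|(1-\chi_V)u_k\|
+C\|\partial_k\chi_V\|_\infty\|w-\nu_V(w)\| .
\]
Since $\nu_V\le2\mu_V$, the Poincar\'e inequality gives
$\|w-\nu_V(w)\|^2\le C\|w-\mu_V(w)\|^2\le C\sum_{i\in V}d_i$. Lemma \ref{l:blocks} now yields
\[
\|(Pw)^{>D}\|^2\le\frac1D\sum_k\|\partial_kPw\|^2\le C\eta M_1+o(1).\qedhere
\]
\end{proof}

The next inequality has no additive error, which allows us to apply it to one block after
another. Write $\Psi=\Psi_{p,\sigma}$.

\begin{lem}\label{l:plant}
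Let $0<\sigma\le M$ and $\frac\sigma{(1-4\eta)\lambda}\le h\le\frac{2\sigma}\lambda$, and
suppose that $\pi_V\le\bar\pi$. Then every monotone $u\colon\{0,1\}^V\to[0,1]$ satisfies
\[
\mu_{p+h}(\Psi\circ u)\ge\nu_V(\Psi\circ U_Vu).
\]
\end{lem}

\begin{proof}
By continuity we may assume $0<u<1$. Let $w=\Psi\circ u$, and let $x\sim\mu_V$ and
$z\sim\nu_V$ be independent. We have
\[
U_Vu(z)=u(z)+\E_x\big[\chi_V(x)(u(x)-u(z))\big],\qquad
\mu_V(w)=\nu_V(w)+\E\big[\chi_V(x)(w(x)-w(z))\big].
\]
Bound $\Psi$ by its supporting line at $u(z)$ and apply Lemma \ref{l:Psi}. This gives
\[
\nu_V(\Psi\circ U_Vu)-\mu_V(w)\le
\E\,\chi_V(x)\big[(A-1)(w(x)-w(z))_++(1-B^{-1})(w(z)-w(x))_+\big].
\]
We must bound the right side by $\mu_{p+h}(w)-\mu_p(w)$. Decompose $w$ into its level sets,
which are increasing. It suffices to show, for each increasing $\mathcal A$ with
$a=\mu_p(\mathcal A)$, that
\begin{equation}\label{e:set}
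(1-\bar\pi)\big(\mu_{p+h}(\mathcal A)-a\big)\ge
(A-1)\min(a,\bar\pi)(1-a)+(1-B^{-1})\min(1-a,\bar\pi)\,a .
\end{equation}
Put $\theta=\frac{\log(p+h)}{\log p}$ and $\theta'=\frac{\log(q-h)}{\log q}$. Then
$1-\theta=\frac{(1+o(1))h}{p\log(1/p)}$ and $\theta'-1=\frac{(1+o(1))h}{q\log(1/q)}$. Hence
\[
\bar\pi^{\theta-1}\ge A^{1+\eta/2},\qquad\bar\pi^{\theta'-1}\le B^{-1-\eta/2}.
\]
The numbers $A-1$, $1-B^{-1}$, $\bar\pi^{\theta-1}-1$ and $1-\bar\pi^{\theta'-1}$ are all
$O(\sigma)$, and $\sigma\bar\pi=o(h)$.

Suppose $a\le1/2$. By \eqref{e:growth}, $\mu_{p+h}(\mathcal A)-a\ge a^\theta-a\ge cha$. So the
second term on the right of \eqref{e:set} is $o(a^\theta-a)$. Moreover,
\[
a^\theta-a\ge\min(a,\bar\pi)(\bar\pi^{\theta-1}-1)\ge(1+\eta/2)(A-1)\min(a,\bar\pi).
\]
The first inequality is clear for $a\le\bar\pi$. On $[\bar\pi,1/2]$ it follows from concavity,
since it holds at both endpoints. This proves \eqref{e:set} in this case.

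Suppose $a\ge1/2$, and put $a'=1-a$. Now $\mu_{p+h}(\mathcal A)-a\ge a'-(a')^{\theta'}\ge cha'$,
so the first term on the right of \eqref{e:set} is negligible. As before,
\[
a'-(a')^{\theta'}\ge\min(a',\bar\pi)(1-B^{-1-\eta/2}).
\]
For $0<\sigma\le M$, the ratio $(1-B^{-1-\eta/2})/(1-B^{-1})$ is at least a constant greater
than $1$ that depends only on $p_0,M,\eta$. So \eqref{e:set} holds again.
\end{proof}

\subsection{Proof of the inequality for two biases}\label{s:two}

\begin{proof}[Proof of Theorem \ref{t:two}]
The function $\Psi(u)-u$ vanishes at $0$ and is $C'\sigma$-Lipschitz, where $C'=C'(p_0,M)$.
Take $\lambda,h,g_*,f_*$ from Lemma \ref{l:freeze}. For a fixed restriction, let $(x,x')$ be
the monotone coupling of $\mu_p$ and $\mu_{p+h}$, and put $v_*=\E[g_*(x)(1-f_*(x'))]$. We
always have
\begin{equation}\label{e:bad}
\mu_{p+h}(f_*)\ge\mu_p(g_*)-v_*\ge\Psi(\mu_p(g_*))-C'\sigma-v_* .
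\end{equation}

Suppose that $g_*$ is regular, with blocks $V_1,\dots,V_m$. Let $X_i$ be the mean of
$\Psi(U_{V_{i+1}}\cdots U_{V_m}g_*)$ when $V_1,\dots,V_i$ have law $\mu_{p+h}$, each later
block $V$ has law $\nu_V$, and the remaining variables have law $\mu_p$. The function
$U_{V_{i+1}}\cdots U_{V_m}g_*$ is monotone, so Lemma \ref{l:plant} applied to $V_i$ gives
$X_i\ge X_{i-1}$. Let $x''$ agree with $x'$ on the blocks and with $x$ elsewhere. Then
\[
\E\,\Psi(g_*(x''))=X_m\ge X_0=\nu(\Psi\circ H)\ge\Psi(\mu_p(g_*))-C'\sigma\sqrt{\Var_\nu(H)} .
\]
For $u,v\in[0,1]$ we have $\Psi(u)\le\min(1,Au)\le v+Au(1-v)$. The law of $(x'',x')$ has
density at most $p_0^{-|G|}$ with respect to the law of $(x,x')$. Also
$|G|\le M_1\lambda e^\lambda\le M_1K^2e^{K^2}$. Hence
\begin{equation}\label{e:good}
\mu_{p+h}(f_*)\ge\Psi(\mu_p(g_*))-C'\sigma\sqrt{\Var_\nu(H)}-\Gamma v_*,
\end{equation}
for some $\Gamma=\Gamma(p_0,M,M_1,K)\ge1$.

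Average \eqref{e:good} over the regular restrictions and \eqref{e:bad} over the others. Lemmas
\ref{l:freeze} and \ref{l:var} give the theorem with $\delta\sigma$ replaced by
$C'\sigma\big(3M/M_1+C(\eta M_1)^{1/4}+o(1)\big)$. This is at most $\delta\sigma$ by the choice
of $M_1$, $\eta$ and $K$.
\end{proof}

\subsection{Removing variables that are somewhere uninfluential}

\begin{lem}\label{l:res}
Let $f$ be a monotone Boolean function, $p_\alpha\le r<p_\beta$ and $0<\xi<1/3$. Let
$X\subseteq[n]$, let $r_i\in[p_\alpha,p_\beta]$ for $i\in X$, and put
$\Sigma=\sum_{i\in X}I_i^{r_i}(f)$. There are functions $g,f'\colon\{0,1\}^{X^c}\to[0,1]$,
with $g$ monotone, such that
\[
I_j^r(g)\le\frac{I_j^r(f)}\xi,\qquad\mu_r(g)\ge\alpha-\frac\Sigma\xi,\qquad
\mu_{p_\beta}(f')\le\beta+3\xi,\qquad\E[g(y)(1-f'(y'))]\le\frac\Sigma\xi,
\]
where $(y,y')$ is the monotone coupling of $\mu_r$ and $\mu_{p_\beta}$.
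\end{lem}

\begin{proof}
Run the process $x_i(s)=\one[Y_i\le s]$ from $s=p_\alpha$ to $s=p_\beta$. For each $i\in X$,
replace $Y_i$ by an independent copy at time $r_i$, treating ties one at a time. At time $s$
the state has law $\mu_s$. The value of $f$ can decrease only at a replacement, so it ever
decreases with probability at most $\Sigma$.

Let $x^1$ and $x^3$ be the initial and final states. Let $x^2=(y,z_-,z_+)$ be the state at
time $r$ after the replacements with $r_i\le r$. Here $y$ is indexed by $X^c$, $z_-$ by the
variables already replaced, and $z_+$ by the rest of $X$. Let $y'$ be the part of $x^3$ on
$X^c$. Put
\[
F(y,z_+)=\E_{z_-}f(y,z_-,z_+),\qquad\bar f(y')=\E[f(x^3)\mid y'].
\]
Since $z_-$ is independent of $(x^1,y,z_+)$, we have $\E[f(x^1)(1-F)]\le\Sigma$. Hence
$\Pr(F\ge1-\xi)\ge\alpha-\Sigma/\xi$. Given $(y,y',z_+)$, the conditional means of $f(x^2)$
and $f(x^3)$ are $F$ and $\bar f$. Hence $\E(F-\bar f)_+\le\Sigma$.

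Let $\zeta$ equal $0$ below $1-2\xi$, equal $1$ above $1-\xi$, and be linear in between. Set
$g(y)=\E_{z_+}\zeta(F(y,z_+))$ and $f'=\one[\bar f\ge1-3\xi]$. The four claims follow, in
order, because $\zeta$ is $\xi^{-1}$-Lipschitz, $\zeta(F)\ge\one[F\ge1-\xi]$,
$f'\le\bar f+3\xi$, and $\zeta(F)(1-f')\le(F-\bar f)_+/\xi$.
\end{proof}

\subsection{Proofs of the main theorems}

From now on $C$ is an absolute constant.

\begin{proof}[Proof of Theorem \ref{t:one}]
Let $t=\max_k\min_{p\in[p_\alpha,p_\beta]}I_k^p(f)$, and let $r_k$ attain the minimum for $k$.
By Russo's lemma there is an $r$ in the middle third of the interval with $I^r(f)\le3/h$. Put
$v=r(1-r)$. Since $r,1-r\ge h/3$, we have $v\ge h/6$.

Apply Lemma \ref{l:res} with $X=\{i:I_i^r(f)>\sqrt t\}$ and $\xi=\epsilon/6$. Then
$\Sigma\le3\sqrt t/h$, and
\[
\mu_r(g)\big(1-\mu_{p_\beta}(f')\big)\ge(\epsilon-\Sigma/\xi)\,\epsilon/2 .
\]
The parameter $\rho$ in \eqref{e:onesided}, for the biases $r$ and $p_\beta$, satisfies
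\[
\log\rho^{-2}=\int_r^{p_\beta}\frac{du}{u(1-u)}\ge\frac h{9v}.
\]
So $\rho^D\le\epsilon^2/4$ for some $D\le C\frac vh\log\frac1\epsilon$. Split the sum in
\eqref{e:onesided} at degree $D$. Lemma \ref{l:low} and the last assertion of Lemma
\ref{l:res} give
\[
\frac{\epsilon^2}2\le\frac{2\Sigma}\xi+\rho^D+
\Big((3/\sqrt v)^D\,\xi^{-3/2}\,t^{1/4}\,\frac3h\Big)^{1/2}.
\]
Therefore $\log\frac1t\le C\big(\log\frac1{\epsilon h}+D\log\frac1v\big)$. Since $v/h\ge1/6$
and $v\le1/4$, we have $\log\frac1h=\log\frac1v+\log\frac vh\le C\frac vh\log\frac1v$. Thus
$\log\frac1t\le C\frac\kappa h\log\frac1\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $h=p_\beta-p_\alpha$. Suppose that the first assertion fails along a sequence of functions
with $t\to0$. By Theorem \ref{t:one},
\[
\delta\le h\log(1/t)\le C\kappa\log\frac1{\min(\alpha,1-\beta)} .
\]
So $h\to0$, and $\kappa$ stays bounded away from $0$. Passing to a subsequence, we may assume
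that $p_\alpha\to p\in(0,1)$ and $h\log(1/t)\to\sigma_0\ge W_{\alpha,\beta}(p)+\delta$.

Fix a small $\xi>0$. Choose $r\in[p_\alpha,p_\alpha+\xi h]$ with
$I^r(f)\le1/(\xi h)=O(\log(1/t))$. Apply Lemma \ref{l:res} with $X=\{i:I_i^r(f)>t^{1-\xi}\}$
and the biases $r_i$ given by the hypothesis. Then $\Sigma=O(t^\xi\log(1/t))\to0$. For
$L=(1-2\xi)\log(1/t)$ and small $t$, the function $g$ has $\max_jI_j^r(g)\le e^{-L}$ and
$I^r(g)=O(L)$. Let $\sigma=(p_\beta-r)L/(1+\xi)$, so that
$(1-4\xi)h\log(1/t)\le\sigma\le h\log(1/t)$. Theorem \ref{t:two}, applied to $g$ and $f'$ with
$\xi$ in place of $\delta$, gives
\[
\beta+3\xi\ge\Psi_{r,\sigma}(\alpha-o(1))-\xi\sigma-o(1)\qquad(t\to0).
\]
Let $t\to0$ and then $\xi\to0$. We obtain $\beta\ge\Psi_{p,\sigma_0}(\alpha)$, that is,
$\sigma_0\le W_{\alpha,\beta}(p)$. This is a contradiction.

Now suppose that $\psi_k(f)\le t$ for all $k$. We may assume $h\ge\delta/\log(1/t)$. By Owen's
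formula, each variable has influence at most $t/h\le t^{1-o(1)}$ somewhere in the interval. So
the first assertion, with $\delta/2$, applies. Optimality was shown in Section \ref{s:ex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kkl}]
Let $L=\log(1/t)$ and $M=1+\max J_p$. We may assume $I^p(f)\le ML$. Apply Theorem \ref{t:two}
with $g=f$. Its last term vanishes, because $f$ is monotone and Boolean. Subtract $\mu_p(f)$,
divide by $\sigma$, and let $\sigma\to0$. This gives
$(1+\delta)I^p(f)/L\ge J_p(\mu_p(f))-\delta$ for $L\ge L_0$, where $\delta$ is arbitrary.

Under the uniform measure, any Boolean function can be made monotone without changing its mean
or increasing any influence \cite{BL,KKL}. So the inequality holds there for all Boolean
functions. Finally, $J_{1/2}(1/2)=1$. If a balanced function has maximal influence
$t\le\frac{\log n}n$, it follows that $nt\ge(1-o(1))\log(1/t)\ge(1-o(1))\log n$.
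\end{proof}

\begin{proof}[Proof of Theorem \ref{t:banz}]
Put $L=\log(1/t)$ and $\varphi(r)=\min(\mu_r(f),1-\mu_r(f))$. For $u\le\epsilon$, the interval
$\{\varphi\ge u\}=[p_u,p_{1-u}]$ contains $1/2$. By Theorem \ref{t:one} its length is at most
$C\log(1/u)/L$. Integrating over $u$ gives $\int_0^1\varphi\le C\log(1/\epsilon)/L$.

If $[p_\epsilon,p_{1-\epsilon}]$ has length at least $1/4$, then $\log(1/\epsilon)/L$ is
bounded below and there is nothing to prove. Otherwise $\mu_{1/4}(f)<\epsilon$, so
$\varphi\ge\mu_{1/4}(f)$ on $[1/4,1/2]$, and $\mu_{1/4}(f)\le4\int\varphi$. In the same way,
$1-\mu_{3/4}(f)\le4\int\varphi$. Also $rI_k^r(f)\le\mu_r(f)$ and $(1-r)I_k^r(f)\le1-\mu_r(f)$,
so $I_k^r(f)\le4\varphi(r)$ on $[1/4,3/4]$. Owen's formula and Russo's lemma now give
\[
\psi_k(f)\le\mu_{1/4}(f)+\big(1-\mu_{3/4}(f)\big)+4\int_{1/4}^{3/4}\varphi
\le12\int_0^1\varphi .\qedhere
\]
\end{proof}

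\end{document}
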